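\documentclass[12pt]{amsart}

\usepackage{amssymb}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\fix}{\operatorname{fix}}
\def\normal{\trianglelefteq}
\theoremstyle{definition}

\numberwithin{equation}{section}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{defn}[equation]{Definition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{rem}[equation]{Remark}
\newtheorem{hyp}[equation]{Hypotheses}

\newcommand{\Case}[2]{\medskip\noindent\emph{Case #1. #2}\ }

\begin{document}

\title[Polynomially Many Collineations]{Finite Projective Planes and Generalised Polygons Have Polynomially Many Collineations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a finite projective plane of order $n$ has at most $n^C$ collineations, where $C$ is an absolute constant. The general bound previously available was $n^{O(\log\log n)}$. More generally, every finite thick generalised polygon contains a bounded number of points whose pointwise stabiliser is trivial. No transitivity is assumed. The proof combines a divisibility argument for orbit lengths with a reduction through normal subgroups, and its last step uses the Classification of Finite Simple Groups.
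\end{abstract}

\maketitle

\section{Introduction}

A great deal is known about collineation groups that act transitively or primitively on a finite geometry. For projective planes we mention the work of Kantor \cite{Kantor} and Gill \cite{Gill}, for generalised hexagons and octagons that of Bamberg, Glasby, Popiel, Praeger and Schneider \cite{BGPPS}, and for generalised quadrangles the recent papers \cite{BFL,DF}. Here we make no assumption about the action, and ask how large the group can be.

A \emph{generalised $d$-gon} is a geometry of points and lines whose incidence graph has diameter $d$ and girth $2d$. It is \emph{thick} if every vertex of this graph has valency at least 3. The thick generalised 3-gons are the projective planes. A \emph{collineation} is an automorphism of the incidence graph that takes points to points.

\begin{defn}
In this paper, \emph{polygon} means a finite thick generalised $d$-gon with $d\ge3$.
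\end{defn}

The Desarguesian plane of order $n=p^e$ has $en^3(n^3-1)(n^2-1)$ collineations, which is less than $n^8\log_2 n$. In an arbitrary plane of order $n$, a proper subplane has order at most $\sqrt n$, by a theorem of Bruck \cite{Bruck}. The plane is therefore generated by $O(\log\log n)$ points, and so it has at most $n^{O(\log\log n)}$ collineations. This observation underlies Miller's isomorphism test of 1978 \cite{Miller}. Later work dealt with wider classes of designs; in particular, Babai and Wilmes \cite{BW} and Chen, Sun and Teng \cite{CST} obtained the bound $v^{O(\log v)}$ for nontrivial Steiner 2-designs on $v$ points. For planes themselves we know of no improvement on the order of growth of the exponent $\log\log n$.

The problem is whether this exponent can be replaced by a constant. It belongs to Babai's programme of bounding the symmetry of highly regular structures (see \cite{Babai95,Babai14}); we know it from his writings, but have not traced its first appearance. We solve it for all polygons. \emph{There is an absolute constant $b$ such that every polygon has a set of at most $b$ points that is fixed pointwise by no nontrivial collineation. Hence a polygon with $v$ points has at most $v^b$ collineations.} This is Corollary~\ref{main}. We do not determine the best exponent.

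Our approach has some resemblance to the study of edge-transitive strongly regular graphs by Morris, Praeger and Spiga \cite{MPS}. They factor out normal subgroups until the Classification of Finite Simple Groups can be applied. The numerical input for that application comes from \cite[Lemma 5.4]{MPS}, where a divisibility property of orbit lengths shows that a certain greatest common divisor is small. Both ideas have loose analogues in our setting. Since a normal quotient of a polygon need not be a polygon, our quotients are taken in the group alone. The proof has four steps:
\begin{enumerate}
\item pass to a subgroup of polynomial index whose fixed-point sets obey an inequality like Bruck's;
\item bound its Sylow subgroups, by comparing common divisors of orbit lengths;
\item deduce a bound for its soluble subgroups;
\item factor out the soluble radical, and bound the quotient.
\end{enumerate}

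Section 2 carries out (1), and contains all the geometry needed for the main result.

Section 3 carries out (2). It also shows that a collineation group of prime power order, on a plane of order $n$, has order less than $n^4$.

Section 4 carries out (3). Up to this point the Classification is not used.

Section 5 carries out (4). The outcome is a theorem about arbitrary permutation groups of degree $N$: if nonidentity elements fix at most $N^{1-c}$ points and the Sylow subgroups have polynomial order, then the whole group has polynomial order (Theorem~\ref{general}).

\section{Reduction to groups that fix a subpolygon}

\noindent
\textbf{Notation:}\quad All groups are finite, and logarithms are to base 2. For a prime $p$, the largest power of $p$ dividing a positive integer $x$ is written $x_p$. If $K\le\Sym(\Omega)$, then $\fix(K)$ is the number of points of $\Omega$ fixed by every element of $K$. A \emph{base} for $K$ is a subset of $\Omega$ whose pointwise stabiliser in $K$ is trivial. We identify a polygon $\Gamma$ with its incidence graph, whose edges are called \emph{flags}, and write $\Aut(\Gamma)$ for its collineation group. A \emph{subpolygon} is an induced subgraph that is a polygon for the same value of $d$.

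\medskip
The following definition isolates the property of planes that we need.

\begin{defn}\label{def:bruck}
Let $0<c<1$. A group $H\le\Sym(\Omega)$ satisfies \emph{Bruck's condition with constant $c$} if, whenever $K\le L\le H$, either $\fix(L)=\fix(K)$ or $\fix(L)\le\fix(K)^{1-c}$.
\end{defn}

We use the following standard facts. For (P1) and (P2), see \cite[Chapter~1]{VM}.
\begin{itemize}
\item[(P1)] A generalised $d$-gon with $d\ge3$ is thick if and only if its incidence graph contains a cycle of length $2d+2$.
\item[(P2)] A polygon has an \emph{order} $(s,t)$ with $s,t\ge2$: each line has $s+1$ points and each point is on $t+1$ lines. We have $d\in\{3,4,6,8\}$ (Feit and Higman), and $s\le t^3$ and $t\le s^3$ (Higman; Haemers and Roos). If $d=3$, then $s=t$ and there are $(s+1)(s^2+s+1)$ flags. If $d$ is even, there are $(s+1)(t+1)\sum_{i=0}^{d/2-1}(st)^i$ flags.
\item[(P3)] If a plane of order $s$ has a proper subplane of order $s'$, then $s\ge s'^2$ \cite{Bruck}.
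\item[(P4)] If a generalised quadrangle of order $(s,t)$ has a subquadrangle of order $(s',t')$ with $s'<s$, then $s\ge s't'$ \cite[2.2.1]{PT}.
\end{itemize}

The first lemma is well known, and we give its proof for completeness.

\begin{lem}\label{fixed}
Let $\Gamma$ be a polygon, and suppose that $K\le\Aut(\Gamma)$ fixes every vertex of a cycle $Z$ of length $2d+2$. Then the subgraph $\Gamma^K$ induced on the fixed vertices of $K$ is a subpolygon.
\end{lem}

\begin{proof}
Two vertices at distance less than $d$ are joined by a unique shortest path. If both are in $\Gamma^K$, then so is this path.

Every vertex $x$ of $\Gamma^K$ has a neighbour in $\Gamma^K$. This is clear if $x$ lies on $Z$. Otherwise, two adjacent vertices of $Z$ have distances of different parity from $x$, so one of them is at distance less than $d$, and the path to it supplies the neighbour. If $x,y\in\Gamma^K$ are at distance $d$ in $\Gamma$, then a neighbour of $x$ in $\Gamma^K$ is at distance $d-1$ from $y$. Thus $\Gamma^K$ has diameter at most $d$.

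A shortest cycle of $\Gamma^K$ has length $2g$ for some $g\ge d$, and its opposite vertices are at distance $g$ in $\Gamma^K$. So $g=d$, and $\Gamma^K$ is a generalised $d$-gon. It contains $Z$, so it is thick by (P1).
\end{proof}

Next we need a form of (P3) that holds for every $d$. A crude one is enough.

\begin{lem}\label{subpolygon}
There is an absolute constant $c_0\in(0,1)$ such that, if a polygon $\Gamma$ with $F$ flags has a proper subpolygon $\Gamma'$ with $F'$ flags, then $F'\le F^{1-c_0}$.
\end{lem}

\begin{proof}
Let the orders be $(s,t)$ and $(s',t')$, so that $s'\le s$ and $t'\le t$. These orders are different, because $\Gamma$ is connected and $\Gamma'\ne\Gamma$. Interchanging points and lines if necessary, we may assume that $s'<s$. We show that $F/F'\ge t/2$.

\Case{1}{$d=3$.}
By (P2) and (P3),
$$\frac{F}{F'}\ge\frac{s^2+s+1}{s+\sqrt s+1}=s-\sqrt s+1\ge\frac s2=\frac t2.$$

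\Case{2}{$d=4$.}
By (P2) and (P4),
$$\frac{F}{F'}\ge\frac{st+1}{s't'+1}\ge\frac{st+1}{s+1}\ge\frac t2.$$

\Case{3}{$d\in\{6,8\}$.}
On each line $\ell$ of $\Gamma'$ choose a point $x_\ell$ outside $\Gamma'$, and let $S_\ell$ be the set of the $t$ lines of $\Gamma$ through $x_\ell$ other than $\ell$. Suppose that $S_\ell$ meets $S_m$, where $\ell\ne m$. Then $\ell$ and $m$ are joined by a path of length 2 or 4 through $x_\ell$. They are also joined by a path of length at most $d$ inside $\Gamma'$. These paths are different, so $\Gamma$ has a cycle of length at most $d+4<2d$, which is impossible. Hence $\Gamma$ has at least $t$ times as many lines as $\Gamma'$, and $F\ge tF'$.

\medskip
In every case (P2) gives $F\le8(st)^4\le8t^{16}\le t^{19}$. Therefore $F'\le2F^{18/19}$, and this is at most $F^{19/20}$ when $F\ge2^{380}$. For the finitely many smaller values of $F$, we have $F'\le F-1\le F^{1-c_0}$ provided that $c_0\le1/20$ is small enough.
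\end{proof}

\begin{prop}\label{reduction}
Every polygon $\Gamma$ has a set of at most $9$ points whose pointwise stabiliser $H$ in $\Aut(\Gamma)$, in its faithful action on the flags, satisfies Bruck's condition with constant $c_0$.
\end{prop}

\begin{proof}
Take the $d+1\le 9$ points of a cycle $Z$ of length $2d+2$. Two points lie on at most one line, so $H$ fixes every vertex of $Z$. If $K\le L\le H$, then Lemma~\ref{fixed} shows that $\Gamma^L$ is a subpolygon of the polygon $\Gamma^K$. These have $\fix(L)$ and $\fix(K)$ flags respectively. Either they are equal, or Lemma~\ref{subpolygon} applies.
\end{proof}

\section{Groups of prime power order}

Under Bruck's condition, a chain of point stabilisers in a group of degree $N$ has length $O(\log\log N)$. The classical bound comes from estimating each index in the chain by $N$. For a $p$-group we can choose the chain so that the indices divide known integers, and these integers cannot all be divisible by large powers of $p$.

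Our first lemma is a version, for chains, of Blichfeldt's theorem \cite{Blichfeldt} that the order of a permutation group divides $\prod(N-f)$, where $f$ runs over the distinct fixed-point numbers of its nonidentity elements.

\begin{lem}\label{chain}
Let $P\le\Sym(\Omega)$ be a $p$-group, with $|\Omega|=N$. There is a chain $P=P_0>P_1>\cdots>P_r=1$ such that the numbers $f_i=\fix(P_i)$ satisfy $f_0<f_1<\cdots<f_r=N$, and $|P|$ divides $\prod_{i=0}^{r-1}(N-f_i)$.
\end{lem}

\begin{proof}
Suppose that $P_i\ne1$ has been defined. The lengths of its nontrivial orbits are powers of $p$ with sum $N-f_i$, so the least of them divides $N-f_i$. Let $P_{i+1}$ be the stabiliser in $P_i$ of a point in a nontrivial orbit of least length. Then $|P_i:P_{i+1}|$ divides $N-f_i$, and $f_{i+1}>f_i$.
\end{proof}

\begin{lem}\label{gcd}
Let $r\ge1$, let $0\le f_0<f_1<\cdots<f_{r-1}<N$ be integers, and let $p$ be prime. Then
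$$\prod_{i=0}^{r-1}(N-f_i)_p\le N\prod_{i=1}^{r-1}f_i.$$
\end{lem}

\begin{proof}
Put $e_i=(N-f_i)_p$ and $E_i=\max\{e_0,\ldots,e_i\}$. For $i\ge1$, put $g_i=\gcd(e_i,E_{i-1})=\min\{e_i,E_{i-1}\}$. Then $g_i$ divides $N-f_i$, and it divides $N-f_j$ for some $j<i$. So it divides the positive integer $f_i-f_j$, and in particular $g_i\le f_i$. Since $e_iE_{i-1}=g_iE_i$, we obtain
$$\prod_{i=0}^{r-1}e_i=E_{r-1}\prod_{i=1}^{r-1}g_i\le N\prod_{i=1}^{r-1}f_i,$$
as required.
\end{proof}

\begin{prop}\label{sylow}
Suppose that $H\le\Sym(\Omega)$ satisfies Bruck's condition with constant $c$, and let $N=|\Omega|$. Then
\begin{enumerate}
\item every nonidentity element of $H$ fixes at most $N^{1-c}$ points, and
\item every Sylow subgroup of $H$ has order at most $N^{1/c}$.
\end{enumerate}
\end{prop}

\begin{proof}
For (1), take $K=1$ and $L$ cyclic in Definition~\ref{def:bruck}. For (2), let $P\ne1$ be a Sylow $p$-subgroup, with a chain as in Lemma~\ref{chain}. Bruck's condition gives $f_i\le f_{i+1}^{1-c}$, so $f_{r-j}\le N^{(1-c)^j}$ for $0\le j\le r$. By Lemma~\ref{gcd},
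$$|P|\le N^{1+(1-c)+(1-c)^2+\cdots}=N^{1/c},$$
which proves (2).
\end{proof}

For planes the same lemmas give an explicit bound. It may be compared with the group of order $n^3$ formed by the unitriangular matrices in the Desarguesian case.

\begin{prop}\label{plane-sylow}
A $p$-group $P$ of collineations of a projective plane of order $n$ has order at most $n^4-n$.
\end{prop}

\begin{proof}
The number of ordered quadrangles in the plane is
$$X=(n^2+n+1)(n^2+n)n^2(n-1)^2.$$
The length of a shortest $P$-orbit on them divides $X$. Let $Q$ be the stabiliser of a quadrangle in such an orbit. Choose a vertex of this quadrangle and a side through it, and let $\Omega$ consist of the other $n$ points of that side. A subgroup of $Q$ whose fixed subplane has order $q$ fixes exactly $q$ points of $\Omega$. Thus $Q$ is faithful on $\Omega$, and by (P3) it satisfies Bruck's condition with constant $1/2$.

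By Lemma~\ref{chain}, $|Q|$ divides $\prod_{i=0}^{r-1}(n-q_i)$, where $r\ge0$ and $2\le q_0<\cdots<q_{r-1}<n$. Here $\prod_{i=0}^{r-1}q_i<n^{1/2+1/4+\cdots}=n$. Applying Lemma~\ref{gcd} to the sequence $0,1,q_0,\ldots,q_{r-1}$ gives
$$\bigl(n(n-1)\bigr)_p\,|Q|\le n(n-1).$$
The remaining factor of $X$ is $(n^2+n+1)\cdot n^2\cdot(n^2-1)$. These three numbers are pairwise coprime, except that the first and last have greatest common divisor 3 when $n\equiv1\pmod 3$. In that case $(n^2+n+1)_3=3$ and $(n^2-1)_3\le n-1$. So the $p$-part of the remaining factor is always at most $n^2+n+1$, and $|P|\le X_p|Q|\le n(n-1)(n^2+n+1)=n^4-n$.
\end{proof}

\section{Nilpotent and soluble groups}

A bound for each Sylow subgroup does not by itself bound the group, since many primes may divide its order. The two conclusions of Proposition~\ref{sylow} together do suffice, and they are all that we assume from now on.

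\begin{hyp}\label{hyps}
Let $a\ge1$ and $0<c<1$. Let $G\le\Sym(\Omega)$, with $|\Omega|=N\ge2$. Suppose that every nonidentity element of $G$ fixes at most $N^{1-c}$ points, and that every Sylow subgroup of $G$ has order at most $N^a$. Put $M=N^{4a/c}$ and $D_0=3\log M$, and suppose that
$$1+\log N<N^{c/2}\qquad\text{and}\qquad D_0^{\,1+\log D_0}<N^c.$$
\end{hyp}

For fixed $a$ and $c$, the last two inequalities hold for all sufficiently large $N$. We begin with the usual counting argument for bases (compare \cite{LS}).

\begin{lem}\label{base}
Let $X\le\Sym(\Omega)$, with $|\Omega|=N$, and suppose that every nonidentity element of $X$ fixes at most $N^{1-c}$ points. If $b$ is a positive integer and $|X|\le N^{cb}$, then $X$ has a base of size at most $b$.
\end{lem}

\begin{proof}
At most $(|X|-1)N^{(1-c)b}<N^b$ of the $b$-tuples of points are fixed by some nonidentity element.
\end{proof}

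\begin{prop}\label{nilpotent}
Under Hypotheses~\ref{hyps}, every nilpotent subgroup $X$ of $G$ has order at most $M$.
\end{prop}

\begin{proof}
Let $\pi$ be the set of primes dividing $|X|$, and for $p\in\pi$ let $P(p)$ be the Sylow $p$-subgroup of $X$. We choose $1\ne Q(p)\le P(p)$ as follows.
\begin{itemize}
\item If $|P(p)|\le N^{c/2}$, take $Q(p)=P(p)$.
\item If $|P(p)|>N^{c/2}$ and $p\ge N^{c/4}$, take $Q(p)$ of order $p$.
\item Otherwise, take $Q(p)$ of the largest possible order not exceeding $N^{c/2}$. This order is greater than $N^{c/2}/p>N^{c/4}$.
\end{itemize}
In each case $Q(p)$ has at most $N^{c/2}$ subgroups of order $p$, and
\begin{equation}\label{PQ}
|P(p)|\le|Q(p)|^{4a/c}.
\end{equation}

Let $\sigma\subseteq\pi$ with $|\sigma|\le1+\log N$, and let $Q$ be the direct product of the groups $Q(p)$ with $p\in\sigma$. Each subgroup of prime order in $Q$ lies in one of the factors. So the number of points with nontrivial stabiliser in $Q$ is at most
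$$|\sigma|\,N^{c/2}N^{1-c}<N.$$
Thus $Q$ has a regular orbit, and $2^{|\sigma|}\le|Q|\le N$.

It follows that $\pi$ has no subset of size $1+\lfloor\log N\rfloor$. We may therefore take $\sigma=\pi$, and then \eqref{PQ} gives $|X|\le|Q|^{4a/c}\le M$.
\end{proof}

To pass from a quotient back to a subgroup we use a standard property of the Frattini subgroup $\Phi$.

\begin{lem}\label{supplement}
If $K\normal X$, then there is a subgroup $L$ of $X$ such that $X=LK$ and $L\cap K$ is nilpotent. If $X/K$ is nilpotent, then $L$ may be taken to be nilpotent.
\end{lem}

\begin{proof}
Choose $L$ minimal subject to $X=LK$. If a maximal subgroup $L_1$ of $L$ did not contain $L\cap K$, we would have $L=L_1(L\cap K)$ and so $X=L_1K$. Hence $L\cap K$ lies in the nilpotent group $\Phi(L)$. If $X/K$ is nilpotent, then so is its homomorphic image $L/\Phi(L)$, and therefore so is $L$.
\end{proof}

We also need the theorem of P\'alfy \cite{Palfy} and Wolf \cite{Wolf}: a soluble irreducible linear group on a finite vector space $V$ has order at most $|V|^{9/4}$.

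\begin{cor}\label{soluble}
Under Hypotheses~\ref{hyps},
\begin{enumerate}
\item every nilpotent quotient of a subgroup of $G$ has order at most $M$, and
\item every soluble subgroup of $G$ has order at most $M^{13/4}$.
\end{enumerate}
\end{cor}

\begin{proof}
Part (1) follows from Lemma~\ref{supplement} and Proposition~\ref{nilpotent}.

For (2), let $S\le G$ be soluble, with Fitting subgroup $F$. By Gasch\"utz's theorem (see \cite[Theorem 1.12]{MW}), $F/\Phi(S)$ is a direct sum of irreducible modules for $S/F$, possibly in different characteristics, and $S/F$ acts faithfully on this sum. Applying the P\'alfy--Wolf theorem to each summand gives $|S/F|\le|F|^{9/4}$. Finally, $|F|\le M$ by Proposition~\ref{nilpotent}.
\end{proof}

\section{The quotient by the soluble radical}

We now turn to insoluble groups, and for these we use two consequences of the Classification. The first is due to Kempe, Pyber and Shalev.

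\begin{thm}[{\cite[Theorem A(2)]{KPS}}]\label{KPS}
If every nonidentity element of a permutation group of degree $D$ moves at least $\log D$ points, then the group has order at most $2^{10D}$.
\end{thm}

The second is a familiar property of the orders of the simple groups.

\begin{lem}\label{simple}
There is an absolute constant $\gamma$ such that every nonabelian simple group $T$, other than $A_m$ with $m\ge7$, has a nontrivial Sylow subgroup $P$ with $|\Aut(T)|\le|P|^\gamma$.
\end{lem}

\begin{proof}
If $T$ is of Lie type, let $P$ be a Sylow subgroup for the defining characteristic. The order formulae in \cite[Tables 5 and 6]{Atlas} give $|T|\le|P|^3$ and $|\Out(T)|\le|T|$, so $|\Aut(T)|\le|P|^6$. Only finitely many other groups remain, and we increase $\gamma$ to accommodate them.
\end{proof}

The alternating groups have no such Sylow subgroups. Their contribution, together with that of the permutations of the simple factors, is collected in a quotient of very small degree.

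\begin{prop}\label{quotient}
Under Hypotheses~\ref{hyps}, $G$ acts on a set $\Sigma$ of size $D\le D_0$ with a kernel $K$ of order at most $M^{\gamma+13/4}$.
\end{prop}

\begin{proof}
Let $R$ be the largest soluble normal subgroup of $G$. Then $|R|\le M^{13/4}$ by Corollary~\ref{soluble}(2). If $R=G$, take $\Sigma$ to be empty. Otherwise the socle of $G/R$ is a product $T_1\times\cdots\times T_r$ of nonabelian simple groups, and its centraliser in $G/R$ is trivial. Let $I$ be the set of those $i$ for which $T_i\cong A_{m_i}$ with $m_i\ge7$.

For $i\in I$, let $\Sigma_i$ be the set of the $m_i$ point stabilisers in the natural action of $T_i$. The group $\Aut(T_i)\cong S_{m_i}$ permutes these faithfully. Let $P_i\le T_i$ be generated by $\lfloor m_i/3\rfloor$ disjoint 3-cycles, so that $|P_i|\ge3^{(m_i-2)/3}\ge2^{m_i/3}$. For $i\notin I$, let $\Sigma_i=\{T_i\}$, and let $P_i$ be the Sylow subgroup given by Lemma~\ref{simple}.

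The group $G$ acts by conjugation on the disjoint union $\Sigma$ of the sets $\Sigma_i$. The subgroup $P_1\times\cdots\times P_r$ of $G/R$ is nilpotent, so Corollary~\ref{soluble}(1) gives
$$2^{|\Sigma|/3}\le\prod_{i=1}^r|P_i|\le M.$$
Hence $|\Sigma|\le D_0$.

The kernel $K$ of this action contains $R$. The group $K/R$ normalises every $T_i$, and centralises those with $i\in I$. It therefore embeds in $\prod_{i\notin I}\Aut(T_i)$, and $|K/R|\le\prod_{i\notin I}|P_i|^\gamma\le M^\gamma$.
\end{proof}

Since $D_0$ is a constant multiple of $\log N$, the estimate $|G/K|\le D!$ would only take us back to $N^{O(\log\log N)}$. To do better we compare the actions on $\Sigma$ and on $\Omega$.

\begin{prop}\label{two-actions}
Under Hypotheses~\ref{hyps}, let $\Sigma$, $D$ and $K$ be as in Proposition~\ref{quotient}. If $H\le G$ and $H\cap K=1$, then $|H|\le NM^{30}$.
\end{prop}

\begin{proof}
Suppose that $|H|>NM^{30}$. The group $H$ is nontrivial and faithful on $\Sigma$, so $D\ge2$. Let $Y$ be the set of nonidentity elements of $H$ that move fewer than $\log D$ points of $\Sigma$. At most $D^j$ permutations of $\Sigma$ move exactly $j$ points, so
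$$|Y|\le(\log D)\,D^{\log D}\le D_0^{\,1+\log D_0}<N^c.$$

For each $\omega\in\Omega$ we have $|H_\omega|\ge|H|/N>M^{30}\ge2^{10D}$. By Theorem~\ref{KPS}, applied to the action on $\Sigma$, the group $H_\omega$ contains an element of $Y$. Thus the fixed-point sets of the elements of $Y$ cover $\Omega$. This gives $N\le|Y|N^{1-c}<N$, a contradiction.
\end{proof}

\begin{thm}\label{general}
For all $a\ge1$ and $0<c<1$ there is a constant $C(a,c)$ with the following property. Let $G$ be a permutation group of degree $N$ in which every nonidentity element fixes at most $N^{1-c}$ points, and every Sylow subgroup has order at most $N^a$. Then $|G|\le N^{C(a,c)}$.
\end{thm}

\begin{proof}
Since $|G|\le N^N$, bounded values of $N$ are covered by increasing the constant. So we may assume Hypotheses~\ref{hyps}.

Let $K$ be as in Proposition~\ref{quotient}. By Lemma~\ref{supplement}, we can write $G=LK$ with $L\cap K$ nilpotent. By Proposition~\ref{nilpotent} and Lemma~\ref{base}, the group $L\cap K$ has a base in $\Omega$ of size at most $b=\lceil4a/c^2\rceil$. Let $H$ be the pointwise stabiliser of this base in $L$. Then $|L:H|\le N^b$ and $H\cap K=1$. Propositions~\ref{quotient} and~\ref{two-actions} now give
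$$|G|\le|K|\,|L:H|\,|H|\le M^{\gamma+34}N^{b+1}.$$
As $M=N^{4a/c}$, the theorem follows.
\end{proof}

\begin{rem}
Neither hypothesis of Theorem~\ref{general} can be omitted. For a prime $p$, consider the permutations $(x,y)\mapsto(x,y+f(x))$ of $\mathbb F_p^2$, where $f$ is a polynomial of degree at most $\sqrt p$. They form a group of degree $N=p^2$ and order at least $p^{\sqrt p}$, whose nonidentity elements fix at most $N^{3/4}$ points. On the other hand, $S_m$ acts on the $N=2^m$ subsets of an $m$-set. Its Sylow subgroups have order less than $N$, but its order is $N^{\Theta(\log\log N)}$.
\end{rem}

Returning to polygons, we obtain the result announced in the introduction.

\begin{cor}\label{main}
There are absolute constants $b$ and $C$ such that the following hold.
\begin{enumerate}
\item The collineation group of a finite thick generalised $d$-gon with $d\ge3$ has a base of at most $b$ points. If there are $v$ points, the group has order at most $v^b$.
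\item A finite projective plane of order $n$ has at most $n^C$ collineations.
\end{enumerate}
\end{cor}

\begin{proof}
Let $\Gamma$ be a polygon with $N$ flags, and let $H$ be the stabiliser of at most 9 points given by Proposition~\ref{reduction}. By Proposition~\ref{sylow} and Theorem~\ref{general}, we have $|H|\le N^{C_0}$, where $C_0=C(1/c_0,c_0)$ is an absolute constant. By Lemma~\ref{base}, $H$ has a base of at most $\lceil C_0/c_0\rceil$ flags. A collineation fixes a flag as soon as it fixes the point of the flag and one other point of its line. This proves (1), with $b=9+2\lceil C_0/c_0\rceil$.

A plane of order $n$ has $n^2+n+1\le n^3$ points, so (2) holds with $C=3b$.
\end{proof}

\end{document}
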